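\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\reptitle}{}
\newtheorem*{repinner}{\reptitle}
\newenvironment{reptheorem}[1]{\renewcommand{\reptitle}{Theorem~\ref{#1}}\begin{repinner}}{\end{repinner}}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\mis}{\textsc{Max Independent Set}\xspace}
\newcommand{\smis}{\textsc{MIS}\xspace}
\newcommand{\Oh}{\mathcal O}
\newcommand{\F}{\mathbb F}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\abs}[1]{\lvert #1\rvert}

\title{Tight Inapproximability of Max Independent Set\\ via Ramsey Graphs}
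\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  In $n$-vertex $K_t$-free graphs, \mis has a simple $\Oh(n^{\frac{t-2}{t-1}})$-approximation algorithm.
  Assuming $\mathrm{NP}\not\subseteq\mathrm{BPP}$, the ratio $n^{\frac{t-1}{t+1}-\varepsilon}$ cannot be achieved [Bonnet '26].
  The two exponents agree only for triangle-free graphs.

  We strengthen the lower bound in two ways.
  First, we prove that it is NP-hard, under deterministic reductions, to $n^{\frac12-\varepsilon}$-approximate \mis in triangle-free graphs.
  For this we construct, in deterministic polynomial time, triangle-free graphs with independence number at most $n^{\frac12+\varepsilon}$, improving on the bound $\Oh(n^{\frac23})$ [Alon '94].
  Second, we obtain the optimal exponent for every $t\geq3$: there is no polynomial-time $n^{\frac{t-2}{t-1}-\varepsilon}$-approximation algorithm in $K_t$-free graphs unless $\mathrm{NP}=\mathrm{ZPP}$.

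  The second reduction applies to every subgraph-closed class.
  Unless $\mathrm{NP}\subseteq\mathrm{P/poly}$, the best ratio within which polynomial-size circuits can estimate the independence number in such a class is, up to a factor $n^\varepsilon$, the maximum of $n/\alpha(G)$ over its $n$-vertex members~$G$.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the \mis problem (\smis), one looks for as many pairwise nonadjacent vertices as possible in a graph~$G$; the optimum is denoted by $\alpha(G)$.
On general $n$-vertex graphs, achieving ratio $n^{1-\varepsilon}$ is NP-hard for every $\varepsilon>0$~\cite{Hastad96,Zuckerman07}.
Bonnet, Thomass\'e, Tran, and Watrigant~\cite{Bonnet20} conjectured that the exponent drops below~$1$ as soon as one induced subgraph is forbidden.
Where it does drop, one would like to know its value.

Consider the graphs with no clique $K_t$, for a fixed $t\geq3$.
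One finds an independent set of size $\Omega(n^{\frac1{t-1}})$ by recursing into a neighborhood of size at least $n^{\frac{t-2}{t-1}}$ if there is one, and proceeding greedily otherwise.
This is an $\Oh(n^{\frac{t-2}{t-1}})$-approximation algorithm; see~\cite{Bonnet20}.
Recently, Bonnet~\cite{Bonnet26} used the Moser--Tardos algorithm to rule out the ratio $n^{\frac{t-1}{t+1}-\varepsilon}$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$.
His main theorem is the case $t=3$, where the resulting exponent $\frac12$ is optimal and improves on the exponent $\frac14$ of~\cite{Bonnet20}.
He left open the gap for $t\geq4$.

Our first result gives the triangle-free bound under the weakest possible assumption.

\begin{theorem}\label{thm:main}
  For every constant $\varepsilon\in(0,\frac14)$, it is NP-hard to distinguish $n$-vertex triangle-free graphs $G$ with $\alpha(G)\geq n^{1-\varepsilon}$ from those with $\alpha(G)\leq n^{\frac12+\varepsilon}$.
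  Hence, unless $\mathrm P=\mathrm{NP}$, \smis has no polynomial-time $n^{\frac12-\varepsilon}$-approximation algorithm in triangle-free graphs, for any $\varepsilon>0$.
\end{theorem}

The obstacle to such a statement is that the negative instances are nearly optimal Ramsey graphs, and must be produced without randomness.
To our knowledge, the best deterministic bound so far is Alon's~\cite{Alon94}, whose triangle-free graphs have independence number $\Oh(n^{\frac23})$.
(See~\cite{Ihringer26,Verbeken26} for recent explicit constructions excluding larger cliques.)
Most of the proof of Theorem~\ref{thm:main} goes into a robust form of the following result.

\begin{theorem}\label{thm:ramsey}
  For every constant $\varepsilon>0$, there is a deterministic algorithm that, given a sufficiently large integer $n$, outputs in time polynomial in $n$ a triangle-free $n$-vertex graph with independence number at most $n^{\frac12+\varepsilon}$.
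\end{theorem}

The exponent $\frac12$ is best possible, by the algorithm above.
The degree of the running time depends on~$\varepsilon$.
Unlike Alon's graphs, ours do not come with an adjacency test running in time polynomial in $\log n$.

The vertices of our Ramsey graph are codewords of a folded Reed--Solomon code~\cite{Guruswami08}.
The codewords that agree on a given window of positions form a \emph{line}.
On each line we place a blow-up of a fixed triangle-free graph, according to the symbol that follows the window.
Random blow-ups on the lines of an incidence structure were used by Dudek and R\"odl~\cite{Dudek11} and by Conlon~\cite{Conlon17}.
Here the randomness is replaced by an expansion property of the code, proved as in Guruswami, Umans, and Vadhan~\cite{Guruswami09}.
It forces a large biclique in every large set of vertices.
We then delete all the edges of triangles that use three different lines.
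For a suitable choice of the codewords, the deleted edges contain no large biclique, so every large set keeps an edge.

To get hardness, we identify the vertices of the Ramsey graph with $k$-tuples of vertices of a hard instance~$H$, and keep an edge if it projects to an edge of $H$ in some coordinate.
For our triangle-free graphs, every identification works.

\medskip

We further show that a \emph{random} identification works for \emph{every} Ramsey graph.
With the $K_t$-free graphs recently discovered by Brada\v{c}~\cite{Bradac26}, this closes the gap for all cliques.

\begin{theorem}\label{thm:cliques}
  Let $t\geq3$ and $\varepsilon>0$ be constants.
  Unless $\mathrm{NP}=\mathrm{ZPP}$, \smis has no polynomial-time $n^{\frac{t-2}{t-1}-\varepsilon}$-approximation algorithm in $n$-vertex $K_t$-free graphs.
\end{theorem}

More generally, let $\mathcal C$ be a subgraph-closed class with arbitrarily large graphs, and set
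\[
  \rho_{\mathcal C}(n):=\max\Bigl\{\frac{n}{\alpha(G)} \Bigm| G\in\mathcal C,\ \abs{V(G)}=n\Bigr\}.
\]
To \emph{estimate $\alpha(G)$ within ratio $\rho$} is to output a number between $\alpha(G)/\rho$ and $\alpha(G)$.
A $\rho$-approximation algorithm does so in particular.

\begin{theorem}\label{thm:classes}
  Let $\mathcal C$ be as above, and let $\varepsilon>0$.
  Polynomial-size circuits can estimate the independence number of the $n$-vertex graphs of $\mathcal C$ within ratio $\rho_{\mathcal C}(n)$.
  If they can do so within ratio $\rho_{\mathcal C}(n)\,n^{-\varepsilon}$ for all sufficiently large $n$, then $\mathrm{NP}\subseteq\mathrm{P/poly}$.
\end{theorem}

Every lower bound on a Ramsey number $r(F,K_s)$, for fixed $F$, thus translates into a hardness result.
For example, $r(C_5,K_s)\geq s^{\frac{10}7-o(1)}$~\cite{Conlon24} gives the hardness exponent $\frac3{10}-\varepsilon$ in graphs with no $C_5$ subgraph, assuming $\mathrm{NP}\not\subseteq\mathrm{P/poly}$.
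The exponent given by~\cite[Theorem~2]{Bonnet26} for this class is $\frac14-\varepsilon$.

Two questions remain.
We do not know how to derandomize Theorem~\ref{thm:cliques} for $t\geq4$.
We also do not determine the exponents for excluded bicliques or for large girth, which were asked for in~\cite{Bonnet26}.
By Theorem~\ref{thm:classes}, for nonuniform estimation in these subgraph-closed classes, what is left is a problem of Ramsey theory.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, $G[U]$ is the subgraph of $G$ induced by $U$, and $[k]:=\{1,\ldots,k\}$.
A set $I$ \emph{dominates} a vertex $v$ if it contains $v$ or a neighbor of~$v$.
Algorithms are deterministic unless we say otherwise.
Our reductions start from the gap form of Zuckerman's theorem.

\begin{theorem}[{\cite[Theorem~1.1 and its proof]{Zuckerman07}}]\label{thm:zuckerman}
  Fix $\delta\in(0,\frac12)$.
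  Telling apart $n$-vertex graphs $H$ with $\alpha(H)\geq n^{1-\delta}$ from those with $\alpha(H)\leq n^\delta$ is NP-hard.
\end{theorem}

We always take $n$ sufficiently large, as instances of bounded size can be solved directly.
The next classical result will supply a gadget of constant size.

\begin{theorem}[\cite{Erdos59}]\label{thm:erdos}
  For every $\beta>0$, some nonempty triangle-free graph $T$ has $\alpha(T)\leq\beta\abs{V(T)}$.
\end{theorem}

All our instances have the following form.
Let $H$ be an $n$-vertex graph, let $R$ be a graph on $N:=n^k$ vertices, called the \emph{host}, and let $\varphi=(\varphi_1,\ldots,\varphi_k)\colon V(R)\to V(H)^k$ be a bijection.
We write $G(R,H,\varphi)$ for the spanning subgraph of $R$ with edge set
\[
  \{uv\in E(R)\mid \varphi_i(u)\varphi_i(v)\in E(H)\text{ for some }i\in[k]\}.
\]
When $R$ is complete, this is the graph power commonly used to amplify gaps, as in~\cite{Berman92,Zuckerman07}.
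For $S\subseteq V(R)$, $i\in[k]$, and $x\in V(H)$, we set
\[
  S_{i,x}:=\{v\in S\mid\varphi_i(v)=x\}.
\]

\section{Construction of the triangle-free host}\label{sec:construction}

Fix an integer $m\geq2$, and define the constants
\[
  k:=2m-1,\qquad L:=64m^3,\qquad d:=2L(m+1),\qquad \eta:=\bigl(2(m+2)^2d\bigr)^{-(m+3)}.
\]
By Theorem~\ref{thm:erdos}, we can fix a triangle-free graph $T$ on a vertex set $\{0,\ldots,b-1\}$ with $\alpha(T)\leq\eta b/8$.
In Sections~\ref{sec:construction} to~\ref{sec:wrap}, $q$ is a prime that is sufficiently large in terms of these constants, and the constants hidden in $\Oh(\cdot)$ may depend on~$m$.

Let $\gamma$ be a generator of $\F_q^*$, and define the set of \emph{directions}
\[
  Y:=\Bigl\{\gamma^{(m+2)i}\Bigm| 0\leq i<\Bigl\lfloor\frac{q-1}{m+2}\Bigr\rfloor\Bigr\}.
\]
The elements $\gamma^jy$, for $y\in Y$ and $0\leq j\leq m+1$, are pairwise distinct.
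Let $\mathcal P$ be the set of polynomials of degree less than $d$ in $\F_q[X]$.
For $f\in\mathcal P$ and $y\in Y$, set
\[
  \pi_y(f):=\bigl(f(y),f(\gamma y),\ldots,f(\gamma^my)\bigr)\in\F_q^{m+1}
  \qquad\text{and}\qquad
  \sigma_y(f):=f(\gamma^{m+1}y).
\]
A \emph{line} of direction $y\in Y$ is a pair $\ell=(y,z)$ with $z\in\F_q^{m+1}$, and $f$ \emph{lies on} $\ell$ if $\pi_y(f)=z$.
There are at most $q^{m+2}$ lines, and every $f$ lies on exactly one line of each direction.
If $f$ lies on $\ell=(y,z)$, its \emph{color on $\ell$} is the vertex $\sigma_y(f)\bmod b$ of $T$, where $\sigma_y(f)$ is read as an integer in $\{0,\ldots,q-1\}$.

We first select polynomials such that no small set of them shares many lines.
For $U\subseteq\mathcal P$, let
\[
  c(U):=\sum_{y\in Y}\bigl(\abs U-\abs{\pi_y(U)}\bigr).
\]
Adding a new element $f$ to $U$ increases $c(U)$ by the number of lines through $f$ that contain an element of~$U$.
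We call $V\subseteq\mathcal P$ \emph{sparse} if
\begin{equation}\label{eq:sparse}
  c(U)\leq\Bigl(2-\frac1m\Bigr)\bigl(\abs U-1\bigr)\qquad\text{for every }U\subseteq V\text{ with }1\leq\abs U\leq L.
\end{equation}

\begin{lemma}\label{lem:sparse}
  A sparse set of size $q^k$ can be computed in time $q^{\Oh(1)}$.
\end{lemma}

\begin{proof}
  We use the deletion method over the standard $L$-wise independent sample space.
  Set $M:=q^k$.
  Identify $\mathcal P$ with the field $\F_{q^d}$, which can be built by exhaustive search, and fix distinct elements $\tau_1,\ldots,\tau_{2M}$ of this field.
  Draw a uniformly random polynomial $g$ of degree less than $L$ over $\F_{q^d}$, and set $f_i:=g(\tau_i)\in\mathcal P$.
  By interpolation, any $L$ of the $f_i$ are independent and uniform in~$\mathcal P$.

  Consider $J\subseteq[2M]$ of size $x$, with $2\leq x\leq L$.
  A \emph{repeat} of $J$ is a pair $(i,y)\in J\times Y$ such that $\pi_y(f_i)=\pi_y(f_{i'})$ for some $i'\in J$ with $i'<i$.
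  When the $f_i$ with $i\in J$ are distinct, the number of repeats is $c(\{f_i\mid i\in J\})$.
  Call $J$ \emph{bad} if it has at least
  \[
    j_x:=\Bigl\lfloor\Bigl(2-\frac1m\Bigr)(x-1)\Bigr\rfloor+1
  \]
  repeats.
  Note that $j_x\leq2L$.
  Also, $mj_x\geq k(x-1)+1$, since $mj_x$ is an integer larger than $k(x-1)$.

  There are at most $(x^2q)^{j_x}$ ways to choose $j_x$ distinct pairs $(i,y)$ and, for each of them, an index $i'<i$ in~$J$.
  Fix such a choice, and reveal the $f_i$ with $i\in J$ by increasing index.
  Each required equality $\pi_y(f_i)=\pi_y(f_{i'})$ prescribes $m+1$ values of $f_i$.
  For a given $i$, the evaluation points involved are distinct, and there are at most $2L(m+1)=d$ of them.
  The values of $f_i$ at these points are therefore independent and uniform.
  So all the equalities hold with probability $q^{-(m+1)j_x}$.
  The expected number of bad sets is thus at most
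  \[
    \sum_{x=2}^L(2M)^x\,x^{2j_x}\,q^{-mj_x}
    \leq\sum_{x=2}^L(2M)^x\,L^{4L}\,\frac{1}{M^{x-1}q}
    =\Oh\Bigl(\frac Mq\Bigr),
  \]
  which is at most $M$ for large~$q$.

  We try all $q^{dL}$ polynomials $g$, listing the bad sets each time, until we find one with at most $M$ bad sets.
  We delete one index from each bad set, and keep $M$ of the remaining indices.
  The corresponding $f_i$ are distinct, as two equal ones would give $\abs Y\geq2=j_2$ repeats.
  They form a sparse set since no bad set survives.
\end{proof}

Let $V$ be the set given by Lemma~\ref{lem:sparse}.
Applied to pairs, \eqref{eq:sparse} shows that two distinct elements of $V$ lie on at most one common line.
A \emph{loose triangle} is a set of three elements of $V$ such that every two of them lie on a common line, but no line contains all three.

We define the graph $R_q$ on the vertex set $V$ by making distinct $u,v$ adjacent when
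\begin{enumerate}
  \item $u$ and $v$ lie on a common line,
  \item their colors on this line are adjacent in $T$, and
  \item no loose triangle contains both $u$ and $v$.
\end{enumerate}

\begin{observation}\label{obs:triangle-free}
  The graph $R_q$ is triangle-free, has $q^k$ vertices, and is built in time $q^{\Oh(1)}$.
\end{observation}

\begin{proof}
  By the first and third conditions, the vertices of a triangle of $R_q$ would all lie on one line.
  This is the only common line of any two of them, so their colors on it would form a triangle of~$T$.
  The other claims follow from Lemma~\ref{lem:sparse}.
\end{proof}

The reduction is now as follows.
Given an $n$-vertex graph $H$, find a prime $q\in[n,2n]$.
Let $R$ be the subgraph of $R_q$ induced by any $N:=n^k$ vertices, let $\varphi\colon V(R)\to V(H)^k$ be any bijection, and output $G:=G(R,H,\varphi)$.
This takes polynomial time, and $G$ is triangle-free.

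\section{Completeness and soundness}\label{sec:soundness}

For an independent set $I$ of $H$, no edge of $G$ has both ends in $\varphi^{-1}(I^k)$.
This uses nothing about the host.

\begin{observation}\label{obs:completeness}
  For every $k$, host $R$, and bijection $\varphi$, we have $\alpha(G(R,H,\varphi))\geq\alpha(H)^k$.
\end{observation}

The rest of this section establishes the following upper bound, where $C:=b^2/\eta$.

\begin{lemma}\label{lem:soundness}
  The graph $G$ built in Section~\ref{sec:construction} satisfies $\alpha(G)\leq(C\alpha(H))^k+knq^{m+2}$.
\end{lemma}

We first show that the third condition in the definition of $R_q$ cannot erase a large biclique.
The proof is a bounded-closure argument, of the kind used by Shelah and Spencer~\cite{Shelah88} for sparse random graphs.

\begin{lemma}\label{lem:survive}
  Let $A,B\subseteq V$ be disjoint sets of size at least $L$.
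  Then there are $u\in A$ and $v\in B$ such that no loose triangle contains both $u$ and $v$.
\end{lemma}

\begin{proof}
  For $U\subseteq V$, let $\cl(U)$ be the smallest superset of $U$ that, whenever it contains two vertices of a loose triangle, also contains the third.
  It is obtained from $U$ by adding such third vertices one at a time.
  We claim that
  \begin{equation}\label{eq:closure}
    \abs{\cl(U)}<2m\abs U\qquad\text{whenever }1\leq\abs U\leq32m^2.
  \end{equation}
  Indeed, each added vertex lies on two distinct lines that contain earlier vertices, so it increases $c$ by at least~$2$.
  If the process reached a set $U'$ of size $2m\abs U\leq L$, we would have
  \[
    c(U')\geq2\bigl(\abs{U'}-\abs U\bigr)=\Bigl(2-\frac1m\Bigr)\abs{U'},
  \]
  contrary to~\eqref{eq:sparse}.

  Suppose now that every pair in $A\times B$ is contained in a loose triangle.
  Set $s:=16m^2$, so that $L=4ms$, and fix $B_0\subseteq B$ of size~$s$.
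  Let $U_0:=\cl(B_0)$.
  For $i=1,\ldots,s$, pick $u_i\in A\setminus U_{i-1}$ and let $U_i:=\cl(B_0\cup\{u_1,\ldots,u_i\})$.
  By~\eqref{eq:closure}, each of these nested sets has size less than $2m\cdot2s=L$, so every $u_i$ can indeed be picked.

  Fix $i\in[s]$.
  For each $v\in B_0$, let $\{u_i,v,w_v\}$ be a loose triangle.
  Then $w_v\in U_i$.
  Moreover $w_v\notin U_{i-1}$, because $v\in U_{i-1}$ and $u_i\notin U_{i-1}$.
  If $w_v=w$, then $v\in\cl(\{u_i,w\})$; by~\eqref{eq:closure}, each $w$ thus arises from fewer than $4m$ vertices~$v$.
  It follows that $\abs{U_i\setminus U_{i-1}}\geq s/(4m)=4m$.
  Summing over $i$ gives $\abs{U_s}\geq4ms=L$, a contradiction.
\end{proof}

To find bicliques, we use the expansion of folded Reed--Solomon codes.
For $S\subseteq\mathcal P$, let
\[
  \Gamma(S):=\bigl\{\bigl(y,\pi_y(f),\sigma_y(f)\bigr)\bigm| y\in Y,\ f\in S\bigr\}\subseteq\F_q^{m+3}.
\]
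The argument for the next lemma is due to Guruswami and Rudra~\cite{Guruswami08} and to Guruswami, Umans, and Vadhan~\cite{Guruswami09}.
We give it in full for our parameters.

\begin{lemma}\label{lem:expansion}
  If $S\subseteq\mathcal P$ and $\abs S\geq q^{m+2}$, then $\abs{\Gamma(S)}\geq\eta q^{m+3}$.
\end{lemma}

\begin{proof}
  Set $h:=\lfloor\abs Y/((m+2)d)\rfloor$.
  For large $q$, we have $q/(2(m+2)^2d)\leq h\leq q-1$, and hence $h^{m+3}\geq\eta q^{m+3}$.
  We assume that $\abs{\Gamma(S)}<h^{m+3}$, and show that $\abs S<q^{m+2}$.

  By counting coefficients, there is a nonzero polynomial $Q\in\F_q[X,Z_0,\ldots,Z_{m+1}]$, of degree less than $h$ in each variable, that vanishes on $\Gamma(S)$.
  For $f\in S$, the univariate polynomial
  \begin{equation}\label{eq:identity}
    Q\bigl(X,f(X),f(\gamma X),\ldots,f(\gamma^{m+1}X)\bigr)
  \end{equation}
  vanishes on $Y$, and has degree at most $(h-1)\bigl(1+(m+2)(d-1)\bigr)<h(m+2)d\leq\abs Y$.
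  It is therefore the zero polynomial.

  Take $\xi$ in the algebraic closure of $\F_q$ with $\xi^{q-1}=\gamma$.
  Then $\xi^{q^i}=\gamma^i\xi$ for all $i\geq0$.
  Thus $\xi$ has $q-1$ distinct conjugates, and is not a root of any nonzero polynomial of degree less than $q-1$ over~$\F_q$.
  Furthermore, $f(\gamma^i\xi)=f(\xi^{q^i})=f(\xi)^{q^i}$.
  Evaluating~\eqref{eq:identity} at $\xi$ shows that, for every $f\in S$, the element $f(\xi)$ is a root of
  \[
    Q^*(Z):=Q\bigl(\xi,Z,Z^q,\ldots,Z^{q^{m+1}}\bigr).
  \]
  View $Q$ as a polynomial in $Z_0,\ldots,Z_{m+1}$ with coefficients in $\F_q[X]$.
  Since $h\leq q-1$, its distinct monomials become distinct powers of $Z$, all with exponent less than $q^{m+2}$, and its nonzero coefficients do not vanish at~$\xi$.
  So $Q^*$ is nonzero and has fewer than $q^{m+2}$ roots.
  As $d\leq q-1$, the map $f\mapsto f(\xi)$ is injective on $\mathcal P$, and $\abs S<q^{m+2}$.
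\end{proof}

Together, the last two lemmas give the property of the host that we need.

\begin{lemma}\label{lem:host}
  Let $S_1,\ldots,S_p\subseteq V$ each have size at least $q^{m+2}$.
  There is $J\subseteq[p]$ with $\abs J\geq p/C$ such that, for all $i,j\in J$, possibly equal, $R_q$ has an edge $uv$ with $u\in S_i$ and $v\in S_j$.
  In particular, $\alpha(R_q)<q^{m+2}$.
\end{lemma}

\begin{proof}
  A \emph{slot} is a pair made of a line $\ell$ and an edge $\kappa\kappa'$ of~$T$.
  There are at most $b^2q^{m+2}/2$ slots.
  A set $S\subseteq V$ \emph{fills} this slot if, among its vertices lying on $\ell$, at least $L$ have color $\kappa$ and at least $L$ have color~$\kappa'$.

  We claim that every $S\subseteq V$ with $\abs S\geq q^{m+2}$ fills at least $\eta q^{m+2}/2$ slots.
  Let $\ell=(y,z)$ be a line on which $S$ fills no slot.
  The colors taken on $\ell$ by at least $L$ vertices of $S$ form an independent set of $T$, and each color corresponds to at most $\lceil q/b\rceil\leq2q/b$ elements of~$\F_q$.
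  The number of values $\sigma_y(f)$, for $f\in S$ lying on $\ell$, is therefore at most
  \[
    \alpha(T)\cdot\frac{2q}b+bL\leq\frac{\eta q}4+bL\leq\frac{\eta q}2.
  \]
  Altogether, such lines account for at most $\eta q^{m+3}/2$ elements of $\Gamma(S)$.
  Every other line accounts for at most $q$ elements.
  By Lemma~\ref{lem:expansion}, there are at least $\eta q^{m+2}/2$ other lines, which proves the claim.

  By averaging, some slot $(\ell,\kappa\kappa')$ is filled by at least $p\eta/b^2=p/C$ of the sets $S_1,\ldots,S_p$.
  Let $J$ be the set of their indices, and let $i,j\in J$.
  Apply Lemma~\ref{lem:survive} to the set $A$ of vertices of $S_i$ with color $\kappa$ on $\ell$, and the set $B$ of vertices of $S_j$ with color $\kappa'$ on~$\ell$.
  These sets are disjoint since $\kappa\neq\kappa'$.
  The resulting pair $u,v$ meets the three conditions for being an edge of~$R_q$.
  The last assertion is the case $p=1$.
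\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:soundness}]
  Let $S$ be an independent set of~$G$.
  For $i\in[k]$, set
  \[
    W_i:=\bigl\{x\in V(H)\bigm|\abs{S_{i,x}}\geq q^{m+2}\bigr\}.
  \]
  Lemma~\ref{lem:host} gives $J\subseteq W_i$ with $\abs J\geq\abs{W_i}/C$ such that, for all distinct $x,x'\in J$, an edge of $R_q$ joins $S_{i,x}$ and $S_{i,x'}$.
  This edge belongs to the induced subgraph $R$, but not to $G$, so $xx'\notin E(H)$.
  Thus $J$ is independent in $H$, and $\abs{W_i}\leq C\alpha(H)$.

  As $\varphi$ is injective, at most $(C\alpha(H))^k$ vertices of $S$ are mapped into $W_1\times\cdots\times W_k$.
  Every other vertex of $S$ is in some $S_{i,x}$ with $x\notin W_i$.
  There are at most $kn$ such sets, each of size less than $q^{m+2}$.
\end{proof}

\section{Wrapping up the triangle-free case}\label{sec:wrap}

Only the choice of $m$ is left.

\begin{reptheorem}{thm:main}
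  For every constant $\varepsilon\in(0,\frac14)$, it is NP-hard to distinguish $N$-vertex triangle-free graphs $G$ with $\alpha(G)\geq N^{1-\varepsilon}$ from those with $\alpha(G)\leq N^{\frac12+\varepsilon}$.
  Hence, unless $\mathrm P=\mathrm{NP}$, \smis has no polynomial-time $N^{\frac12-\varepsilon}$-approximation algorithm in triangle-free graphs, for any $\varepsilon>0$.
\end{reptheorem}

\begin{proof}
  Choose $m$ such that $k=2m-1\geq4/\varepsilon$.
  Let $H$ be an $n$-vertex instance of Theorem~\ref{thm:zuckerman} with $\delta:=\varepsilon$.
  Section~\ref{sec:construction} turns it, in polynomial time, into a triangle-free graph $G$ on $N=n^k$ vertices.

  If $\alpha(H)\geq n^{1-\varepsilon}$, then $\alpha(G)\geq N^{1-\varepsilon}$ by Observation~\ref{obs:completeness}.
  If $\alpha(H)\leq n^\varepsilon$, then Lemma~\ref{lem:soundness}, together with $q\leq2n$ and $m+3=(k+7)/2$, gives
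  \[
    \alpha(G)\leq C^kN^\varepsilon+\Oh(n^{m+3})=\Oh\bigl(N^{\frac12+\frac7{2k}}\bigr).
  \]
  As $\frac7{2k}<\varepsilon$, this is at most $N^{\frac12+\varepsilon}$ for large~$n$.

  For the second assertion, we may take $\varepsilon\leq\frac12$.
  The first assertion for $\varepsilon/3$ then gives a gap of $N^{\frac12-\frac{2\varepsilon}3}>N^{\frac12-\varepsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ramsey}]
  Choose $m\geq2$ such that $k=2m-1\geq3/\varepsilon$.
  Given $n$, find a prime $q\in[n^{1/k},4n^{1/k}]$, and output the subgraph of $R_q$ induced by any $n$ vertices.
  By Observation~\ref{obs:triangle-free}, it is triangle-free and is built in polynomial time.
  By Lemma~\ref{lem:host}, its independence number is less than $q^{m+2}=\Oh(n^{\frac12+\frac5{2k}})$, which is at most $n^{\frac12+\varepsilon}$ for large~$n$.
\end{proof}

\section{Generalization to $K_t$-free graphs and subgraph-closed classes}\label{sec:generalization}

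From now on, $k$ is any positive integer and the host is arbitrary.
We can no longer use Lemma~\ref{lem:host}, and we draw $\varphi$ at random instead.
The analysis combines two known ideas: the union bound behind the randomized graph products of Berman and Schnitger~\cite{Berman92}, and the description of independent sets by short fingerprints, which goes back to Kleitman and Winston~\cite{Kleitman82}.

\begin{lemma}\label{lem:random}
  Let $H$ have $n$ vertices, let $R$ have $N=n^k$ vertices, and let $\varphi\colon V(R)\to V(H)^k$ be a uniformly random bijection.
  With probability at least $1-1/N$, the graph $G:=G(R,H,\varphi)$ satisfies
  \[
    \alpha(G)\leq6\alpha(H)^k+\bigl(kn\,\alpha(R)+1\bigr)\log_2(N+1).
  \]
\end{lemma}

\begin{proof}
  A \emph{fingerprint} is a family $\mathcal I=(I_{i,x})_{i\in[k],\,x\in V(H)}$ of independent sets of $R$, possibly empty.
  There are at most $(N+1)^{kn\alpha(R)}$ fingerprints.
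  Given $\mathcal I$, a vertex $v\in V(R)$, and $i\in[k]$, let
  \[
    D_i(v):=\{x\in V(H)\mid I_{i,x}\text{ dominates }v\text{ in }R\},
  \]
  and let $\Lambda_i(v)$ be the set of isolated vertices of $H[D_i(v)]$.
  Each $\Lambda_i(v)$ is independent in $H$, so the list
  \[
    \Lambda_{\mathcal I}(v):=\Lambda_1(v)\times\cdots\times\Lambda_k(v)
  \]
  has size at most $\alpha(H)^k$.
  For a fixed $\mathcal I$, these lists do not depend on~$\varphi$.

  We claim that, for every $\varphi$ and every independent set $S$ of $G$, some fingerprint $\mathcal I$ satisfies $\varphi(v)\in\Lambda_{\mathcal I}(v)$ for all $v\in S$.
  Let $I_{i,x}$ be a maximal independent set of $R[S_{i,x}]$.
  Take $v\in S$ and $i\in[k]$, and set $x:=\varphi_i(v)$.
  By maximality, $I_{i,x}$ dominates $v$, so $x\in D_i(v)$.
  Consider any other $x'\in D_i(v)$.
  Since $v\notin I_{i,x'}$, there is $u\in I_{i,x'}\subseteq S$ with $uv\in E(R)$.
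  We have $\varphi_i(u)=x'$ and $uv\notin E(G)$, hence $xx'\notin E(H)$.
  Thus $x$ is isolated in $H[D_i(v)]$, as claimed.

  Let $s$ be the ceiling of the bound in the statement.
  It suffices to show that $\Pr[\alpha(G)\geq s]\leq1/N$, and we may assume that $s\leq N$.
  For a fixed fingerprint $\mathcal I$, the probability that at least $s$ vertices $v$ satisfy $\varphi(v)\in\Lambda_{\mathcal I}(v)$ is at most
  \[
    \binom Ns\,\alpha(H)^{ks}\,\frac{(N-s)!}{N!}=\frac{\alpha(H)^{ks}}{s!}\leq\Bigl(\frac{\mathrm e\,\alpha(H)^k}s\Bigr)^s\leq2^{-s}.
  \]
  By the claim and a union bound, $\Pr[\alpha(G)\geq s]\leq(N+1)^{kn\alpha(R)}\,2^{-s}\leq1/(N+1)$.
\end{proof}

\begin{corollary}\label{cor:gap}
  Fix $\delta\in(0,\frac12)$ and $k:=\lceil2/\delta\rceil$.
  For large $n$, in the setting of Lemma~\ref{lem:random}:
  \begin{itemize}
    \item if $\alpha(H)\geq n^{1-\delta}$, then $\alpha(G)\geq N^{1-\delta}$ for every $\varphi$;
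    \item if $\alpha(H)\leq n^\delta$, then $\alpha(G)\leq7N^\delta\alpha(R)$ with probability at least $1-1/N$.
  \end{itemize}
\end{corollary}

\begin{proof}
  The first item is Observation~\ref{obs:completeness}.
  The second follows from Lemma~\ref{lem:random}, since $\alpha(H)^k\leq N^\delta$ and $n\leq N^{\delta/2}$.
\end{proof}

For Theorem~\ref{thm:cliques}, we need to sample a good $K_t$-free host in polynomial time.
We recall the construction of Brada\v{c}~\cite{Bradac26}.
For $t\geq3$ and a prime power $q$, let $B_{t,q}$ be the following digraph, denoted by $D^*(t-1,q)$ in his paper.
Its vertices are the ordered pairs $(a,b)$ of one-dimensional subspaces of $\F_q^t$ with $a\perp b$, for the standard bilinear form.
There is an arc from $(a,b)$ to $(a',b')$ when $a\perp b'$ and $a'\not\perp b$.
This digraph has no loops, and its number of vertices is
\[
  \frac{q^t-1}{q-1}\cdot\frac{q^{t-1}-1}{q-1}\geq q^{2t-3}.
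\]
A tuple $(w_1,\ldots,w_s)\in V(B_{t,q})^s$ is \emph{forward independent} if there is no arc from $w_i$ to $w_j$ with $i<j$.

\begin{theorem}[{\cite[Lemmas~2.11 and~2.12]{Bradac26}}]\label{thm:bradac}
  For every $t\geq3$, there is a constant $C_t>0$ such that the following holds for every sufficiently large prime power~$q$.
  The digraph $B_{t,q}$ contains no transitive tournament on $t$ vertices, and for $s:=\lceil C_t\,q\ln^2q\rceil$, it has at most $(C_t\,q^{t-1})^s$ forward independent $s$-tuples.
\end{theorem}

The sampling step below is a variant of the one in~\cite{Bradac26}.

\begin{corollary}\label{cor:sample}
  For every fixed $t\geq3$, one can sample in time $N^{\Oh(1)}$ an $N$-vertex graph $R$ that is always $K_t$-free, and satisfies $\alpha(R)=\Oh(N^{\frac1{t-1}}\ln^2N)$ with probability $1-o(1)$.
\end{corollary}

\begin{proof}
  Let $q$ be the least power of $2$ with $q^{t-1}\geq N$.
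  Draw vertices $w_1,\ldots,w_N$ of $B_{t,q}$ independently and uniformly.
  Define $R$ on $[N]$ by making $i<j$ adjacent when there is an arc from $w_i$ to~$w_j$.
  As there are no loops, a $K_t$ in $R$ would give $t$ distinct vertices spanning a transitive tournament.
  So $R$ is $K_t$-free.
  With $s$ as in Theorem~\ref{thm:bradac}, the expected number of independent sets of size $s$ in $R$ is at most
  \[
    \binom Ns\Bigl(\frac{C_t\,q^{t-1}}{q^{2t-3}}\Bigr)^s\leq\Bigl(\frac{\mathrm e\,C_tN}{s\,q^{t-2}}\Bigr)^s\leq\Bigl(\frac{\mathrm e}{\ln^2q}\Bigr)^s=o(1).\qedhere
  \]
\end{proof}

Sampling $R$ and $\varphi$ takes polynomially many uniform choices from sets of polynomial size.
With fair coins, each choice can be simulated in polynomial time up to an exponentially small statistical error, while always returning a member of the set.
This adds $o(1)$ to the failure probabilities, and does not affect the statements that hold for every outcome.

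\begin{reptheorem}{thm:cliques}
  Let $t\geq3$ and $\varepsilon>0$ be constants.
  Unless $\mathrm{NP}=\mathrm{ZPP}$, \smis has no polynomial-time $N^{\frac{t-2}{t-1}-\varepsilon}$-approximation algorithm in $N$-vertex $K_t$-free graphs.
\end{reptheorem}

\begin{proof}
  Suppose that such an algorithm exists.
  Set $\delta:=\min\{\varepsilon/3,1/4\}$ and $k:=\lceil2/\delta\rceil$.
  Given an $n$-vertex instance $H$ of Theorem~\ref{thm:zuckerman}, sample a host $R$ on $N=n^k$ vertices by Corollary~\ref{cor:sample}, and then a uniformly random bijection~$\varphi$.
  The graph $G:=G(R,H,\varphi)$ is a subgraph of $R$, hence is $K_t$-free.
  Run the algorithm on $G$, and accept if the returned set $S$ has size at least $N^{\frac1{t-1}+2\delta}$.

  If $\alpha(H)\geq n^{1-\delta}$, then by Corollary~\ref{cor:gap} we always have
  \[
    \abs S\geq N^{1-\delta-\frac{t-2}{t-1}+\varepsilon}\geq N^{\frac1{t-1}+2\delta},
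  \]
  and we accept.
  If $\alpha(H)\leq n^\delta$, then with probability $1-o(1)$,
  \[
    \abs S\leq7N^\delta\alpha(R)=\Oh\bigl(N^{\frac1{t-1}+\delta}\ln^2N\bigr),
  \]
  and we reject for large~$n$.
  Hence $\mathrm{NP}\subseteq\mathrm{coRP}$.
  Taking complements gives $\mathrm{coNP}\subseteq\mathrm{RP}$, so $\mathrm{NP}\subseteq\mathrm{coRP}\subseteq\mathrm{coNP}\subseteq\mathrm{RP}$.
  Therefore $\mathrm{NP}=\mathrm{RP}\cap\mathrm{coRP}=\mathrm{ZPP}$.
\end{proof}

If the approximation algorithm is itself randomized, with success probability at least $\frac23$, the same test has two-sided error and gives $\mathrm{NP}\subseteq\mathrm{BPP}$.

For a general class we may be unable to sample a good host, but a circuit can have one built in.

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
  Let $a(N):=N/\rho_{\mathcal C}(N)$ be the least independence number of an $N$-vertex graph of~$\mathcal C$.
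  Every such graph $G$ has $a(N)\leq\alpha(G)\leq N$.
  So the circuit with constant output $a(N)$ achieves ratio $\rho_{\mathcal C}(N)$.

  Now suppose that polynomial-size circuits achieve ratio $\rho_{\mathcal C}(N)N^{-\varepsilon}$ for all large~$N$.
  Set $\delta:=\min\{\varepsilon/3,1/4\}$ and $k:=\lceil2/\delta\rceil$.
  For the $n$-vertex instances $H$ of Theorem~\ref{thm:zuckerman}, set $N:=n^k$, and hard-wire the number $a(N)$ and an $N$-vertex graph $R\in\mathcal C$ with $\alpha(R)=a(N)$.
  Draw $\varphi$ at random.
  The graph $G(R,H,\varphi)$ is a subgraph of $R$, so it belongs to $\mathcal C$, and we can estimate its independence number.

  We apply Corollary~\ref{cor:gap}.
  If $\alpha(H)\geq n^{1-\delta}$, the estimate is always at least
  \[
    \frac{N^{1-\delta}}{\rho_{\mathcal C}(N)N^{-\varepsilon}}=a(N)N^{\varepsilon-\delta}\geq a(N)N^{2\delta}.
  \]
  If $\alpha(H)\leq n^\delta$, then with probability at least $1-1/N\geq\frac12$ it is at most $7a(N)N^\delta<a(N)N^{2\delta}$.

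  We remove the randomness by Adleman's argument~\cite{Adleman78}.
  Draw $n^2$ independent bijections, and accept if all the estimates are at least $a(N)N^{2\delta}$.
  Each instance is misclassified with probability at most $2^{-n^2}$, and there are fewer than $2^{n^2}$ graphs on the vertex set~$[n]$.
  Some choice of the bijections is thus correct on all instances, and we hard-wire it.
  This gives $\mathrm{NP}\subseteq\mathrm{P/poly}$.
\end{proof}

\paragraph*{AI disclosure.}
The new proofs and the text of this paper were produced by an AI system.

\end{document}
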